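\documentclass[10pt,oneside]{amsart}
\usepackage[paper=a4paper,text={140mm,215mm},centering]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\N{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\sign{\operatorname{sign}}
\def\sgn{\operatorname{sgn}}
\def\rank{\operatorname{rank}}
\def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}
\def\id{\mathrm{id}}
\def\lsign{\sign^{(2)}}
\def\rhot{\rho^{(2)}}
\def\Bsc{B^{\mathrm{sc}}}

\begin{document}

\title[Cheeger--Gromov universal bounds via reflections]
{Cheeger--Gromov universal bounds with small coefficients, and without
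triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cha proved that the von Neumann $\rho$-invariants of a closed $3$-manifold
triangulated with $n$ tetrahedra are at most $363090\,n$ in absolute value.
We strengthen this theorem in two directions. First, we lower the
coefficient to $1/3$, and show that it cannot be lowered to $1/44$. For
surgery descriptions we find the optimal coefficient of the framing term.
Second, we remove the triangulation. For any closed topological
$(4k-1)$-manifold we give a bound that is linear in the amount of rational
homology visible at one fixed scale. As an application, the Cheeger--Gromov
inequality holds with no curvature hypothesis, with $\vol^{1+\delta}$ in
place of the volume. For $k\ge2$ one cannot take $\delta=0$.
\end{abstract}

\maketitle

\section{Introduction and main results}

To a closed $(4k-1)$-manifold $M$ and a homomorphism
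$\phi\colon\pi_1(M)\to G$, Cheeger and Gromov associated a real number
$\rhot(M,\phi)$. They proved that $|\rhot(M,\phi)|\le C_k\vol(M)$ for every
$\phi$, provided that $M$ has a Riemannian metric with $|\sec|\le1$ and
injectivity radius at least~$1$~\cite{CG}. Chang and Weinberger extended the
definition to topological manifolds~\cite{CW}. Cha then showed that a bound
independent of $\phi$ exists for every topological manifold, and obtained an
explicit one in dimension three. Recall that the \emph{simplicial complexity}
of a $3$-manifold is the least number of tetrahedra in a simplicial complex
homeomorphic to it.

\begin{theorem}[Cha {\cite[Theorem 1.5]{Cha}}]\label{thm:cha}
If $M$ is a closed $3$-manifold of simplicial complexity $n$, then
$|\rhot(M,\phi)|\le 363090\cdot n$ for every $\phi$.
\end{theorem}

Manifolds in this paper are oriented, and compact unless the contrary is
said.

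\subsection{Background and motivation}

Lim reduced the coefficient in Theorem~\ref{thm:cha} to $189540$, and to
$2340$ for spherical space forms~\cite{Lim1}. For injective $\phi$, Lim and
Weinberger proved a linear bound in every dimension $4k-1$, and report the
coefficient $12$ in dimension three~\cite{LW}. Lim has since improved the
dependence of their constant on the dimension~\cite{Lim2}. For arbitrary
$\phi$, a linear bound for PL manifolds in every dimension $4k-1$ is due to
Cha and Lim~\cite{CL}. We address two questions left by this work.

\begin{question}\label{q:1}
How small can the coefficients be made?
\end{question}

\begin{question}\label{q:2}
Is there a linear bound that needs neither a triangulation nor a curvature
bound?
\end{question}

The first is raised in \cite[Remark 1.10]{Cha}. The second is suggested by
the fact that Cha's bound for topological manifolds comes with no estimate.
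It is also related to the problem, posed in the introduction of \cite{LW}, of
finding a smooth counterpart of bounds that allow unbounded local geometry.

\subsection{Main results on $3$-manifolds}

\begin{theorem}\label{thm:third}
If $M$ is a closed $3$-manifold of simplicial complexity $n$, then
\[
|\rhot(M,\phi)|\le \frac n3
\]
for every homomorphism $\phi$ from $\pi_1(M)$ to any group.
\end{theorem}

As in \cite{Cha}, let $\Bsc(n)$ be the supremum of $|\rhot(M,\phi)|$ over all
$\phi$ and all $M$ of simplicial complexity at most $n$. Cha showed that
$\limsup\Bsc(n)/n\ge1/288$. The next statement shows that the coefficient in
Theorem~\ref{thm:third} is within a factor $15$ of the optimal one.

\begin{proposition}\label{prop:lower}
$\displaystyle\liminf_{n\to\infty}\frac{\Bsc(n)}{n}\ge\frac{361}{15840}>\frac1{44}$.
\end{proposition}

For a framed link $L\subset S^3$ with framings $n_i$, let $c(L)$ be the
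crossing number and let $f(L)=\sum|n_i|$. The Heegaard and surgery bounds in
\cite[Theorems 1.8 and 1.9]{Cha} are deduced from Theorem~\ref{thm:cha}.
Inserting Theorem~\ref{thm:third} in the same deductions replaces
$251258280\,\ell$ by $231\,\ell$, where $\ell$ is the Heegaard--Lickorish
complexity, and replaces $69713280\,c(L)+34856640\,f(L)$ by
$64\,c(L)+32\,f(L)$. At the price of a larger multiple of $c(L)$, we can
determine the coefficient of $f(L)$ exactly.

\begin{theorem}\label{thm:framing}
If $M$ is obtained by surgery on a framed link $L\subset S^3$, then
\[
|\rhot(M,\phi)|\le \tfrac13 f(L)+454\,c(L)
\]
for every $\phi$. The coefficient $\frac13$ cannot be decreased, whatever the
coefficient of $c(L)$ is.
\end{theorem}

\subsection{A linear bound for topological manifolds}

For a subset $O$ of a metric space, $O^\epsilon$ denotes its open
$\epsilon$-neighborhood. The following quantity will take the place of the
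number of simplices.

\begin{definition}
The \emph{homological size} of a compact metric space $M$ at scale $\epsilon$
is
\[
b_\epsilon(M)=\sup_{O\subset M\text{ open}}
\rank\big(H_*(O;\Q)\to H_*(O^\epsilon;\Q)\big),
\]
where the rank is summed over all degrees.
\end{definition}

\begin{theorem}\label{thm:size}
For each $N$ there are constants $\epsilon_N,C_N>0$ with the following
property. Let $M$ be a closed topological $(4k-1)$-manifold, with any metric
inducing its topology, and let $\phi\colon\pi_1(M)\to G$ be a homomorphism.
Suppose that $M=A_1\cup\dots\cup A_N$, where the $G$-cover given by $\phi$ is
trivial over the $1$-neighborhood of each $A_i$. Then
\[
|\rhot(M,\phi)|\le C_N\cdot b_{\epsilon_N}(M).
\]
\end{theorem}

The sets $A_i$ need not be connected. By dimension theory, a sufficiently
large multiple of any metric satisfies the hypothesis with $N=4k$, for all
$\phi$ at once. A triangulation with $n$ top simplices gives such a metric
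with $b_{\epsilon_N}(M)\le C(k)\,n$; see Remark~\ref{rem:triangulated}. So
Theorem~\ref{thm:size} contains the linear bounds of \cite{Cha} and \cite{CL},
apart from the values of the constants. It also applies to manifolds that have
no triangulation, and it charges nothing for torsion or for homology that dies
below the scale $\epsilon_N$. For instance, if $X$ has small diameter, then
$b_\epsilon(M\times X)$ is at most $b_{\epsilon/2}(M)$ times the total Betti
number of $X$, however many simplices $X$ requires.

As an application we remove the curvature hypothesis from the Cheeger--Gromov
inequality.

\begin{theorem}\label{thm:inj}
For every $k\ge1$ and $\delta>0$ there is a constant $C$ such that
\[
|\rhot(M,\phi)|\le C\cdot\vol(M)^{1+\delta}
\]
for every closed Riemannian $(4k-1)$-manifold $M$ of injectivity radius at
least $1$ and every $\phi$. The statement is false for $\delta<0$. If
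$k\ge2$, it is also false for $\delta=0$.
\end{theorem}

We do not determine the optimal coefficient in Theorem~\ref{thm:third}, we do
not estimate $\epsilon_N$ and $C_N$, and we do not know whether $\delta=0$ is
allowed in dimension three.

\subsection{Ingredients of the proofs}

Both main bounds come from bordisms made by reflecting $M\times[0,1]$, in the
manner of Davis~\cite{Davis}. The closest earlier idea is the use of relative
hyperbolization in~\cite{LW}. For Theorem~\ref{thm:third} we let the mirrors
meet at angle $\pi/3$. The small cancellation condition that we need then says
only that the $1$-skeleton has no loops or multiple edges, so no subdivision
is required.

For Theorem~\ref{thm:size} we use $N$ commuting reflections and the group
$G^N$. Here the mirrors may have arbitrarily complicated topology. To get
around this we move them in a family parametrized by a product of surfaces,
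and reduce to Novikov's codimension one argument~\cite{Nov}. This device is
adapted from Gromov's proof of the topological invariance of rational
Pontryagin classes~\cite{Gro96}. The Mayer--Vietoris estimate for ranks is
from~\cite{Gro81}.

\subsubsection*{Organization of the paper}
Section~\ref{sec:prelim} collects facts on $\rhot$ and two gluing lemmas.
Section~\ref{sec:third} proves Theorem~\ref{thm:third}, and
Section~\ref{sec:optimal} proves Proposition~\ref{prop:lower} and
Theorem~\ref{thm:framing}. Sections~\ref{sec:size} and~\ref{sec:inj} prove
Theorems~\ref{thm:size} and~\ref{thm:inj}; they do not depend on
Sections~\ref{sec:third} and~\ref{sec:optimal}.

\section{Signature defects and gluing along tori}\label{sec:prelim}

\subsection{Basic properties}

A space is \emph{over $\Gamma$} if it is equipped with a principal
$\Gamma$-cover. Its homology is then taken with coefficients in the group von
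Neumann algebra $\N\Gamma$, unless other coefficients are shown. We write
$\dim$ for the $L^2$-dimension, which is additive for short exact sequences of
arbitrary modules~\cite[Chapter 6]{Luck}. The \emph{rank} of a map is the
dimension of its image. Statements about $\lsign_\Gamma$ include the ordinary
signature as the case $\Gamma=1$. We use the following standard facts; see
\cite{CG}, \cite{CW}, \cite[Section 2.1]{Cha} and \cite{Luck}.

\begin{enumerate}
\item[(R1)] $\rhot(M,\phi)$ depends only on $M$ and $\ker\phi$. It vanishes
for trivial $\phi$, changes sign with the orientation, and is additive under
disjoint union and connected sum.
\item[(R2)] If $W$ is a topological $4k$-manifold over $\Gamma$, then
$\rhot(\partial W)=\lsign_\Gamma W-\sign W$.
\item[(R3)] $|\lsign_\Gamma W|$ is at most the dimension of the cokernel of
$H_{2k}(\partial W)\to H_{2k}(W)$.
\item[(R4)] If a torus is over $\Gamma$ and its fundamental group has infinite
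image, then its homology has dimension zero.
\item[(R5)] Let $M'\to M$ be a connected cover of finite degree $D$ of a
smooth manifold. If $\ker\phi$ and $\ker\psi$ lie in $\pi_1(M')$, then
\[
\rhot(M,\phi)-\rhot(M,\psi)=\tfrac1D\big(\rhot(M',\phi)-\rhot(M',\psi)\big).
\]
\end{enumerate}
In (R5), both sides are the difference of the $L^2$ $\eta$-invariants of the
same two covers. From (R2) and the K\"unneth formula we also have
\begin{equation}\label{eq:product}
\rhot(M\times X,\phi)=\sign(X)\cdot\rhot(M,\phi)
\end{equation}
for a closed manifold $X$ of dimension divisible by four, where $\phi$ is
pulled back from~$M$. Finally, $\rhot(T^3,\phi)=0$ for all $\phi$, because
$-\id$ reverses the orientation of $T^3$ and preserves every subgroup of
$\pi_1(T^3)$.

\subsection{Two gluing lemmas}

\begin{lemma}\label{lem:local}
Let $T$ be a union of disjoint tori in a closed $3$-manifold $N$. Let
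$\psi_\pm\colon\pi_1(N)\to\Gamma_\pm$ have the same kernel on each component
of $N\smallsetminus T$, and infinite image on each torus. Then
$\rhot(N,\psi_+)=\rhot(N,\psi_-)$.
\end{lemma}

\begin{proof}
We may assume $N$ is connected. Let $W$ be $N\times[-1,1]$ with an open
tubular neighborhood of $T\times0$ removed. It consists of two copies of
$N\times I$, glued along the components $N_j$ of $N$ cut open along~$T$. Form
the graph of groups with two vertex groups $\Gamma_\pm$ and one edge group
$\psi_+(\pi_1N_j)\cong\psi_-(\pi_1N_j)$ for each $j$. Its fundamental group
$\Pi$ contains $\Gamma_\pm$, and $\psi_\pm$ extend to a homomorphism
$\pi_1(W)\to\Pi$. The boundary of $W$ consists of $N$, $-N$ and $3$-tori. So
it suffices to show that both signatures of $W$ vanish.

The reflection of $[-1,1]$ gives $\sign W=0$. Over $\Pi$, consider the exact
sequence
\[
H_2(N)\oplus H_2(N)\to H_2(W)\to H_1(N\smallsetminus T)\to H_1(N)\oplus H_1(N).
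\]
The kernel of $H_1(N\smallsetminus T)\to H_1(N)$ is a quotient of
$H_2(N,N\smallsetminus T)\cong H_1(T)$, which has dimension zero by (R4).
Hence $\lsign_\Pi W=0$ by (R3).
\end{proof}

The second lemma is a crude form of Wall's non-additivity theorem.

\begin{lemma}\label{lem:wall}
Let $P_1,P_2,P_3$ be $3$-manifolds over $\Gamma$ with the same boundary $T$
over $\Gamma$, where $T$ is a union of $j$ tori. Then
\[
|\rhot(P_1\cup-P_2)+\rhot(P_2\cup-P_3)+\rhot(P_3\cup-P_1)|\le4j.
\]
\end{lemma}

\begin{proof}
Attach the three manifolds $P_i\times I$ to $T\times D^2$ along the products
of $T$ with three disjoint arcs of $\partial D^2$. The result $W$ is bounded
by the three closed manifolds in the statement, and
$W\simeq P_1\cup_TP_2\cup_TP_3$. The kernel of
\[
H_2(W)\to H_2(W,P_1\cup P_2)\cong H_2(P_3,T)\to H_1(T)
\]
is generated by the images of $H_2(P_3)$ and $H_2(P_1\cup P_2)$, so it comes
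from $\partial W$. By (R3), each of the two signatures of $W$ is at most $2j$
in absolute value.
\end{proof}

\section{Bounds from triangulations of $3$-manifolds}\label{sec:third}

In this section we prove Theorem~\ref{thm:third}. We may assume that $M$ is
connected. Fix a triangulation with vertex set $V$, edge set $E$ and $n$
tetrahedra. There are $2n$ triangles and $\chi(M)=0$, so
\begin{equation}\label{eq:euler}
|E|-|V|=n.
\end{equation}
Represent $\phi$ by elements $a_{vw}\in G$ on the oriented edges, with
$a_{wv}=a_{vw}^{-1}$ and with $a_{uv}a_{vw}=a_{uw}$ on each triangle. Put
$a_{vv}=1$.

\subsection{An enlargement of the group}

Define
\[
\Gamma=\big\langle G,\ c_v\ (v\in V)\ \big|\
(c_v^{-1}a_{vw}c_w)^3\ \ (vw\in E)\big\rangle,
\]
with one relator for each unoriented edge. Reversing an edge inverts its
relator.

We use the weight test of Bogley and Pride~\cite[Sections 1 and 2]{BP}.
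Consider a relative presentation $\langle G,\mathbf x\mid\mathbf r\rangle$ in
which no relator is a cyclic permutation of its own inverse, of another
relator, or of the inverse of another relator. Its star graph has vertex set
$\mathbf x^{\pm1}$, and a cyclic subword $xgy$ of a relator, with
$x,y\in\mathbf x^{\pm1}$ and $g\in G$, gives an edge from $x^{-1}$ to $y$ with
label $g$. Only one period of a periodic relator is used for this. Suppose the
edges have weights $\theta\ge0$ such that $\sum(1-\theta)\ge2$ over all the
corners of each relator, and such that every nonempty cyclically reduced
closed path with trivial label has weight at least~$2$. The test says that the
presentation is then aspherical, and that $G$ injects into the group it
defines.

\begin{lemma}\label{lem:inject}
The homomorphism $G\to\Gamma$ is injective.
\end{lemma}

\begin{proof}
The corner $c_v^{-1}a_{vw}c_w$ joins $c_v$ to $c_w$, and the corner
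$c_wc_v^{-1}$ joins $c_w^{-1}$ to $c_v^{-1}$. So the star graph consists of
two copies of the $1$-skeleton of $M$. It has no loops or multiple edges,
because the triangulation is simplicial. Give every edge the weight $2/3$.
Each relator has six corners, and each nonempty cyclically reduced closed path
has at least three edges, so the test applies.
\end{proof}

We also use the Coxeter group
\[
C=\langle s_v\ (v\in V)\mid s_v^2,\ (s_vs_w)^3\ \ (vw\in E)\rangle.
\]
There is a homomorphism $\Gamma\to C$ that kills $G$ and sends $c_v$ to $s_v$.
For a simplex $\tau$, the subgroup $C_\tau$ generated by the $s_v$ with
$v\in\tau$ is the Coxeter group on these generators~\cite[Chapter 4]{Davis}.
Its subgroup of words of even length is generated by the elements
$r_{vw}=s_vs_w$, with the presentation
\begin{equation}\label{eq:even}
C_\tau^+=\langle r_{vw}\ (v,w\in\tau)\mid r_{uv}r_{vw}=r_{uw},\ r_{vw}^3=1\rangle.
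\end{equation}

\subsection{Construction of the bordism}

Write $M=H'\cup H$, where $H'$ is the standard regular neighborhood of the
$1$-skeleton and $H$ is the complementary handlebody. Let $D_v$ be the
intersection of $H'$ with the dual $3$-cell of $v$. Each $D_v$ is a ball. Two
of these balls meet in a disk $D_{vw}$ if $vw\in E$, and are disjoint
otherwise. No three of them meet.

Let $A$ be the symmetric group on $V\sqcup\{*\}$, and let $t_v\in A$ be the
transposition of $v$ and~$*$. Then $t_vt_w$ has order three for $v\ne w$, so
$s_v\mapsto t_v$ defines a homomorphism $C\to A$. Put
\[
Y=\big(A\times M\times[0,1]\big)\big/\sim,\qquad
(\sigma,x,1)\sim(\sigma t_v,x,1)\quad\text{for }x\in D_v.
\]
We call $\sigma\times M\times[0,1]$ an even or odd \emph{chamber}, according
to the parity of $\sigma$. Six chambers meet cyclically around each copy of
$D_{vw}$, so $Y$ is a $4$-manifold. Orient it by giving each chamber the
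product orientation multiplied by the sign of $\sigma$. Then
\[
\partial Y=(A\times M)\sqcup N,\qquad N=(A\times H\times1)/\sim.
\]
Moreover $Y$ is obtained from a collar of $A\times M$ by attaching $|A|/2$
one-handles $D_v\times D^1$ for each vertex $v$, and $|A|/6$ two-handles
$D_{vw}\times D^2$ for each edge $vw$. Let $p\colon Y\to M$ be the projection.

We define $\psi\colon\pi_1(Y)\to\Gamma$ by reading a word along a loop in
general position. The loop picks up
\begin{itemize}
\item $a_{vw}$ when it passes, inside an even chamber, from the part over the
dual cell of $v$ to the part over the dual cell of $w$;
\item $c_v$ when it crosses $D_v$ from an even chamber to an odd one, and
$c_v^{-1}$ when it crosses in the other direction.
\end{itemize}
A small loop around a stratum of codimension two reads the empty word, or
$a_{uv}a_{vw}a_{wu}$ for a triangle $uvw$, or $(c_v^{-1}a_{vw}c_w)^3$. So
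$\psi$ is well defined. It is trivial on the odd copies of $M$. By
Lemma~\ref{lem:inject}, its kernel on each even copy is $\ker\phi$. Let
$\psi_0$ be the composition of $\psi$ with $\Gamma\to C$. It records the
sequence of mirrors $D_v$ that a loop crosses.

\begin{proposition}\label{prop:defect}
We have $|\lsign_\Gamma Y|=\frac12|A|\cdot|\rhot(M,\phi)|$.
\end{proposition}

\begin{proof}
Left multiplication by an odd permutation reverses the orientation of $Y$ and
preserves $\psi_0$. Hence $\sign Y=\lsign_CY=0$. Since $\psi_0$ is trivial on
$A\times M$, (R2) gives $\rhot(N,\psi_0)=0$. By (R2) over $\Gamma$, it remains
to show that $\rhot(N,\psi)=\rhot(N,\psi_0)$. We check the hypotheses of
Lemma~\ref{lem:local}.

For a triangle $\tau$ of $M$, the disk $H\cap\tau$ has three sides, one on
each $D_v$ with $v\in\tau$. So $N_\tau=N\cap p^{-1}(\tau)$ is a closed
oriented surface tiled by triangles, with six at each vertex. It is therefore
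a union of tori. The image under $\psi_0$ of the fundamental group of each of
these tori is the kernel of $C_\tau\to A$. This kernel is infinite, since
$C_\tau$ is the Euclidean $(3,3,3)$ triangle group. The image under $\psi$ is
then infinite too.

The surfaces $N_\tau$ are disjoint, and they cut $N$ into pieces each of which
lies over a single tetrahedron $\Delta$. By \eqref{eq:even} and the cocycle
condition on $\Delta$, there is a homomorphism
\[
j\colon C_\Delta^+\to\Gamma,\qquad j(s_vs_w)=c_v^{-1}a_{vw}c_w .
\]
Take a loop in $p^{-1}(\Delta)$ based in an odd chamber. Whenever it enters an
even chamber through $D_v$ and leaves through $D_w$, it picks up
$c_v^{-1}a_{vw}c_w$. Thus $\psi=j\circ\psi_0$ on such loops. Since $\psi_0$
also factors through $\psi$, the two have the same kernel on each piece.
\end{proof}

\subsection{Estimating the signature}

\begin{proposition}\label{prop:rank}
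Over $\Gamma$, we have $\dim H_2(Y,A\times M)\le\frac16|A|\cdot n$.
\end{proposition}

\begin{proof}
This module is the kernel of the boundary map $\partial$ from two-handles to
one-handles. The domain of $\partial$ has dimension $\frac16|A||E|$. By
\eqref{eq:euler}, it suffices to show that $\partial$ has rank at least
$\frac16|A||V|$.

Fix a triangle $\tau$. The handles indexed by the vertices and edges of $\tau$
have cores parallel to the $1$-cells and $2$-cells of the hexagonal tiling of
$N_\tau$ dual to its triangles. So the kernel of $\partial$ on these
two-handles is $H_2(N_\tau)$, which has dimension zero by (R4). They therefore
contribute rank $\frac36|A|$.

Order the other vertices so that each $v$ is joined by an edge to a vertex $w$
that is earlier or lies in $\tau$. Add the two-handles indexed by these edges
$vw$, in order. Each two-handle indexed by $vw$ runs exactly once over some
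one-handle indexed by $v$. No other two-handle indexed by $vw$, and none that
was added earlier, runs over that one-handle. So each of the $|V|-3$ steps
raises the rank by $\frac16|A|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
By (R3) and the exact sequence of the pair $(Y,A\times M)$, we have
$|\lsign_\Gamma Y|\le\dim H_2(Y,A\times M)$. Propositions~\ref{prop:defect}
and~\ref{prop:rank} give $\frac12|\rhot(M,\phi)|\le\frac16n$.
\end{proof}

\section{On optimal coefficients}\label{sec:optimal}

\subsection{A lower bound for triangulations}

Let $\pi\subset SU(2)$ be a finite subgroup, and let $e^{\pm i\theta_g}$ be
the eigenvalues of $g\in\pi$. By \cite[Proposition 2.12]{APS},
\begin{equation}\label{eq:aps}
\rhot(S^3/\pi,\id)=\frac1{|\pi|}\sum_{g\ne1}\cot^2\frac{\theta_g}2
\end{equation}
for a suitable orientation of $S^3$. In particular, as in
\cite[Lemma 7.1]{Cha},
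\begin{equation}\label{eq:lens}
\rhot(L(n,1),\id)=\frac{(n-1)(n-2)}{3n}\in\Big[0,\frac n3\Big].
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Besides $\pm1$, the binary icosahedral group has $30$ elements with
$\theta=\pi/2$, $20$ each with $\theta=\pi/3$ and $2\pi/3$, and $12$ each with
$\theta=j\pi/5$ for $1\le j\le4$. Since $\sum_{j=1}^4\cot^2(j\pi/10)=12$,
formula \eqref{eq:aps} gives the value
\[
\tfrac1{120}\big(30+20\cdot3+20\cdot\tfrac13+12\cdot12\big)=\tfrac{361}{180}
\]
for the Poincar\'e sphere. Bj\"orner and Lutz triangulated this manifold with
$90$ tetrahedra~\cite{BL}. The connected sum of $r$ copies thus has a
triangulation with $88r+2$ tetrahedra, and $\Bsc(88r+2)\ge361r/180$. Since
$\Bsc$ is nondecreasing, the claim follows.
\end{proof}

\subsection{The coefficient of the framing}

Let $N_e$ be the circle bundle over the torus with
\[
\pi_1(N_e)=\langle a,b,\mu\mid \mu\text{ central},\ [a,b]=\mu^e\rangle.
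\]
For $1\le m\le\infty$, let $H_m$ be the quotient of the Heisenberg group
$\langle x,y,z\mid z=[x,y]\text{ central}\rangle$ in which $z$ has order $m$.
Define $\phi_m\colon\pi_1(N_e)\to H_m$ by $a\mapsto x$, $b\mapsto y^e$,
$\mu\mapsto z$. We put $\infty^{-2}=0$.

\begin{lemma}\label{lem:nil}
There is a sign $\varepsilon$, depending only on orientation conventions, such
that
\[
\big|\rhot(N_e,\phi_m)-\varepsilon\tfrac e3(1-m^{-2})\big|\le2.
\]
\end{lemma}

\begin{proof}
Since $N_0=T^3$, we may assume $e\ne0$. View $N_e$ as the torus bundle over
the circle with monodromy
$\left(\begin{smallmatrix}1&e\\0&1\end{smallmatrix}\right)$. As
$H_1(SL_2(\Z);\Z)=\Z/12$, twelve copies of $N_e$ bound a torus bundle $W$ over
a connected surface. The boundary components are $\pi_1$-injective. The
$L^2$-Betti numbers of $W$ vanish, since its fibers are $\pi_1$-injective
tori. By Meyer's formula~\cite{Meyer}, each boundary component contributes
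$\pm(e/3-\sgn e)$ to $\sign W$. Hence
\[
\rhot(N_e,\id)=\varepsilon(e/3-\sgn e).
\]
This settles the case $m=\infty$, in which $\phi_m$ is injective.

For finite $m$, the kernel of $\phi_m$ is $\langle\mu^m\rangle$. The subgroup
$\langle a^m,b^m,\mu^m\rangle$ defines a cover $N_{em}\to N_e$ of degree
$m^3$. The restriction $\phi'$ of $\phi_m$ to this cover kills the fiber. So
it extends over the disk bundle, which is homotopy equivalent to a torus, and
$|\rhot(N_{em},\phi')|\le2$. By (R5),
\[
\rhot(N_e,\phi_m)=\varepsilon\tfrac e3(1-m^{-2})
-\varepsilon(1-m^{-3})\sgn e+m^{-3}\rhot(N_{em},\phi').\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:framing}]
Optimality follows from \eqref{eq:lens}, applied to the $n$-framed unknot.

A split unknotted component with framing $\pm n$ gives a summand
$\pm L(n,1)$. If $n=0$, its invariants vanish, since $S^1\times S^2$ bounds
$S^1\times D^3$. If $n>0$ and $\phi$ has image of order $m$ on the summand,
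then by (R5) its invariant is, up to sign,
$\rhot(L(n,1),\id)-\frac1m\rhot(L(n/m,1),\id)$. This is at most $n/3$ in
absolute value. So we may assume that $L$ is nonempty and has no split
unknotted component. Then each component makes at least two passages through
the crossings of any diagram, and the number $j$ of components is at most
$c(L)$.

Let $X$ be the exterior of $L$, with meridians $\mu_i$ and zero-framed
longitudes $\lambda_i$. Let $m_i$ be the order of $\phi(\mu_i)$. Form $M'$ by
gluing to each boundary torus of $X$ a copy of $F\times S^1$, where $F$ is a
torus with one hole, so that $\partial F=\lambda_i$ and $S^1=\mu_i$.
Equivalently, $M'$ is the zero surgery on the link obtained by forming the
connected sum of each component of $L$ with a copy of the Borromean rings.
That link has at most $c(L)+6j$ crossings. By \cite[Theorem B]{Cha2}, the zero
surgery on a link with $c$ crossings and no split unknotted component has
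simplicial complexity at most $192c$, unless it is $S^3$.
Theorem~\ref{thm:third} therefore bounds every invariant of $M'$ by
$64(c(L)+6j)$.

Amalgamate $G$ successively with the groups $H_{m_i}$, identifying $z$ with
$\phi(\mu_i)$. The resulting group contains $G$ and each $H_{m_i}$. Since
$\phi(\lambda_i)=\phi(\mu_i)^{-n_i}$, we can extend $\phi$ over the $i$th copy
of $F\times S^1$ by sending the generators of $\pi_1(F)$ to $x$ and
$y^{-n_i}$. The union of this copy with the $i$th surgery solid torus is
$(N_{-n_i},\phi_{m_i})$. Apply Lemma~\ref{lem:wall} to $X$, the solid tori and
the copies of $F\times S^1$. Together with Lemma~\ref{lem:nil} it gives, for a
universal choice of sign,
\[
\Big|\rhot(M,\phi)\pm\frac13\sum_in_i(1-m_i^{-2})\Big|
\le64(c(L)+6j)+4j+2j\le454\,c(L).\qedhere
\]
\end{proof}

\section{Bounds from homological size}\label{sec:size}

In this section we prove Theorem~\ref{thm:size}.

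\subsection{Signatures of separating hypersurfaces}

The following is an $L^2$ form of Novikov's observation~\cite{Nov}.

\begin{lemma}\label{lem:novikov}
Let $U$ be a possibly noncompact $(4l+1)$-manifold over $\Gamma$. Suppose that
$U=U_+\cup_ZU_-$, where $Z$ is a compact bicollared hypersurface with
$\partial Z=Z\cap\partial U$. Then
\[
|\lsign_\Gamma Z|\le\rank\big(H_{2l}(Z)\to H_{2l}(U)\big).
\]
\end{lemma}

\begin{proof}
Let $K_\pm$ be the kernel of $H_{2l}(Z)\to H_{2l}(U_\pm)$. By the
Mayer--Vietoris sequence, the kernel of $H_{2l}(Z)\to H_{2l}(U)$ is
$K_++K_-$. The intersection form vanishes on each $K_\pm$, since the
Poincar\'e dual of a class in $K_\pm$ extends over $U_\pm$.

Modulo the radical, $H_{2l}(Z)$ is the sum of a positive definite module $V_+$
and a negative definite module $V_-$. An isotropic submodule meets both
trivially, so its dimension is at most $\min(\dim V_+,\dim V_-)$. Hence the
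quotient by $K_++K_-$ has dimension at least
\[
\dim V_++\dim V_--2\min(\dim V_+,\dim V_-)=|\lsign_\Gamma Z|.\qedhere
\]
\end{proof}

\subsection{A family of reflection bordisms}

By adding empty sets $A_i$, we may assume $N=2r+1$ with $r\ge1$. We first make
some choices that depend only on $N$.

There is a smooth bundle of closed surfaces over a closed surface $\Sigma$
whose total space has nonzero signature~\cite{Atiyah}. Let
$\pi\colon X\to B=\Sigma^r$ be its $r$th power, with fiber $\Phi$. Then
$\sign X\ne0$. Since $\Sigma\times\R$ embeds in $\R^3$, induction on $r$ gives
an open embedding
\[
e\colon B\times(-1,1)\to(-\tfrac12,\tfrac12)^N .
\]
Let $\Omega$ be its image. Define $F\colon\R^N\times\R\times\R^N\to\R^N$ by
\[
F_i(w,t,y)=y_i^2+t+w_i-2 .
\]

Now let $M$, $\phi$ and $A_i$ be as in the theorem. Define
$u\colon M\to[-1,1]^N$ by
\[
u_i(x)=\max\{-1,\ 1-2\dist(x,A_i)\}.
\]
Each $u_i$ is $2$-Lipschitz, at each point some $u_i$ equals $1$, and the
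$G$-cover $\widetilde M$ is trivial over $\{u_i>-1\}$. Let $U$ be the set of
\[
(x,t,y,\xi,s)\in M\times[0,\infty)\times\R^N\times X\times(-1,1)
\quad\text{with}\quad F(u(x),t,y)=e(\pi(\xi),s).
\]
It is a bundle with fiber $\Phi$ over an open subset of
$M\times[0,\infty)\times\R^N$. So it is an oriented noncompact topological
manifold of dimension $4(k+r)+1$, with boundary $\{t=0\}$. The function
$s\colon U\to(-1,1)$ is proper. Since $|F_i|<\frac12$ on $U$, the following
hold there.
\begin{enumerate}
\item[(a)] $t<\frac32$, because some $u_i(x)$ equals $1$.
\item[(b)] If $|y_i|<\frac12$, then $u_i(x)>-\frac14$, by (a).
\item[(c)] If $t<\frac12$, then $y_i\ne0$ for all $i$.
\end{enumerate}
For $t<\frac12$ the equations can be solved for $y$, uniquely up to signs.
This gives a collar of
\[
\partial U=\{\pm1\}^N\times M\times X\times(-1,1)
\]
on which $s$ is the projection to the last factor.

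For each $i$, define a principal $G$-cover $E_i$ of $U$ as follows. Over
$\{y_i>-\frac12\}$ it is the pullback of $\widetilde M$. Over
$\{y_i<\frac12\}$ it is the product cover. By (b), a trivialization of
$\widetilde M$ over $\{u_i>-1\}$ glues the two parts. Together the $E_i$ make
$U$ a manifold over $\Gamma=G^N$.

By topological transversality~\cite[Essay III, \S1]{KS}, we can make $s$
transverse to $0$ by a small compactly supported perturbation that is fixed
near $\partial U$. All dimensions involved are at least seven. The zero set is
a compact separating bicollared hypersurface $Z\subset\{|s|\le\frac12\}$, with
$\partial Z=\{\pm1\}^N\times M\times X$.

\begin{proposition}\label{prop:family}
We have $|\lsign_\Gamma Z-\sign Z|=|\sign X|\cdot|\rhot(M,\phi)|$.
\end{proposition}

\begin{proof}
The reflection $y_i\mapsto-y_i$ preserves the original function $s$ and
reverses the orientation of $U$. So, up to an overall sign, the copy of
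$M\times X$ indexed by $\omega\in\{\pm1\}^N$ has orientation
$\prod_i\omega_i$. On this copy, $E_i$ is given by $\phi$ if $\omega_i=1$ and
is trivial otherwise. The homomorphism to $G^N$ is therefore trivial for
$\omega=(-1,\dots,-1)$, and has the same kernel as $\phi$ for every
other~$\omega$. The sum of $\prod_i\omega_i$ over these other $\omega$ is
$\pm1$. Now apply (R1), (R2) and \eqref{eq:product}.
\end{proof}

\subsection{Estimating the rank}

We have no control over the homology of $Z$ itself, but we can bound its image
in $U$.

\begin{proposition}\label{prop:boxes}
There are $\eta,C>0$, depending only on $N$, such that the rank of
$H_*(Z)\to H_*(U)$ is at most $C\cdot b_{\eta/2}(M)$, both over $\Gamma$ and
over the trivial group.
\end{proposition}

\begin{proof}
Define $q\colon U\to\R^{2N+1}$ by $q=(u(x),t,y)$. We use the supremum norm on
$\R^{2N+1}$. A \emph{box} is a product of open intervals, possibly empty. Call
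a box \emph{small} if it lies in $F^{-1}(\Omega)$ and its sides are shorter
than $\frac12$.

The set $q(Z)$ lies in the compact set
\[
\big\{(w,t,y)\ \big|\ w\in[-1,1]^N,\ t\ge0,\
F(w,t,y)\in e(B\times[-\tfrac12,\tfrac12])\big\},
\]
which depends only on $N$. Cover this set by $J$ boxes whose closures lie in
small boxes. Then choose $\eta>0$ so that the $2^{J-1}\eta$-neighborhoods of
these boxes are small. For open sets $\cA\subset\cA'$ in $\R^{2N+1}$, let
$r(\cA,\cA')$ be the rank of $H_*(q^{-1}\cA)\to H_*(q^{-1}\cA')$. Put
$\beta=\dim_\Q H_*(\Phi;\Q)\cdot b_{\eta/2}(M)$. It suffices to prove the
following claim for $j=J$.

\smallskip\noindent
\emph{Claim.} If $\cA$ is a union of $j$ boxes whose
$2^{j-1}\eta$-neighborhoods are small, then
$r(\cA,\cA^{2^{j-1}\eta})\le(2^j-1)\beta$.
\smallskip

Let $R=Q\times R'$ be a small box, where $Q$ is its factor in the
$w$-coordinates. The $\Phi$-bundle defining $U$ is pulled back from
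$F^{-1}(\Omega)$, and $R$ is contractible. So
\[
q^{-1}(R)\cong u^{-1}(Q)\times(R'\cap\{t\ge0\})\times\Phi,
\]
compatibly with passing to smaller boxes. The middle factor is convex or
empty. If $u^{-1}(Q)$ is nonempty, then some $u_i$ equals $1$ at one of its
points, and so exceeds $\frac12$ on all of it. Thus $\widetilde M$ is trivial
over $u^{-1}(Q)$. For each $i$, one of the inequalities $y_i>-\frac12$ and
$y_i<\frac12$ holds throughout $R$. It follows that every $E_i$ is trivial
over $q^{-1}(R)$, and ranks inside $q^{-1}(R)$ can be computed with rational
coefficients. Since $u$ is $2$-Lipschitz, we have
$u^{-1}(Q_0)^{\eta/2}\subset u^{-1}(Q_0^\eta)$ for any box $Q_0\subset\R^N$.
The K\"unneth formula now gives the claim for $j=1$.

For $j>1$, write $\cA=\cB\cup R$, where $R$ is a box and $\cB$ is a union of
$j-1$ boxes. Put $\delta=2^{j-2}\eta$. We compare the Mayer--Vietoris
sequences for $\cA$, $\cA^\delta$ and $\cA^{2\delta}$. If the boundary of a
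class over $\cA$ dies over $\cB^\delta\cap R^\delta$, then the image of that
class over $\cA^\delta$ comes from $\cB^\delta$ and $R^\delta$. Hence
\[
r(\cA,\cA^{2\delta})\le r(\cB\cap R,\ \cB^\delta\cap R^\delta)
+r(\cB^\delta,\cB^{2\delta})+r(R^\delta,R^{2\delta}).
\]
Both $\cB\cap R$ and $\cB^\delta$ are unions of $j-1$ boxes, and
$(\cB\cap R)^\delta\subset\cB^\delta\cap R^\delta$. By induction the right
side is at most $2(2^{j-1}-1)\beta+\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
By Lemma~\ref{lem:novikov} and Proposition~\ref{prop:boxes}, both
$|\lsign_\Gamma Z|$ and $|\sign Z|$ are at most $C\cdot b_{\eta/2}(M)$. Since
$|\sign X|\ge1$, Proposition~\ref{prop:family} gives the theorem with $C_N=2C$
and $\epsilon_N=\eta/2$.
\end{proof}

\begin{remark}\label{rem:triangulated}
Suppose $M$ has a triangulation, not necessarily PL, with $n$ top simplices.
Put $N=4k$. Give $M$ the supremum metric in barycentric coordinates,
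multiplied by $2N^2$. Let $p_1\ge\dots\ge p_N\ge p_{N+1}=0$ be the largest
barycentric coordinates of a point. Since $p_1\ge1/N$, the sets
$A_i=\{p_i-p_{i+1}\ge N^{-2}\}$ cover $M$. The $1$-neighborhood of $A_i$ lies
in $\{p_i>p_{i+1}\}$. This is a disjoint union of open subsets of vertex
stars, so every cover is trivial over it. Finally, a subdivision of mesh less
than $\epsilon$ has a subcomplex between any $O$ and $O^\epsilon$. Hence
$b_\epsilon(M)\le C(k,\epsilon)\,n$.
\end{remark}

\section{Bounds from volume and injectivity radius}\label{sec:inj}

In this section $M$ is a closed Riemannian manifold of dimension $d=4k-1$,
volume $V$, and injectivity radius at least $1$. By Croke's
inequality~\cite[Proposition 14]{Croke}, there is $c=c(d)>0$ such that
\begin{equation}\label{eq:croke}
\vol B(x,r)\ge c\,r^d\qquad\text{for }r\le\tfrac12 .
\end{equation}
In particular $V$ is bounded below. We need a cover as in
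Theorem~\ref{thm:size} and an estimate of $b_\epsilon(M)$. The first comes
from the ball growing argument used for graph decompositions, as in~\cite{LS}.
The second is a version of Gromov's covering by balls of controlled
growth~\cite[Section 6.4]{Gro83}.

\begin{lemma}\label{lem:cover}
For $N\ge4d$ there is $\kappa=\kappa(d,N)>0$ such that, with
$h=\kappa V^{-4/N}$, the manifold $M$ is a union of $N$ sets over whose
$h$-neighborhoods every cover is trivial.
\end{lemma}

\begin{proof}
Take $\kappa$ so small that $h\le1$. Let $S$ be a maximal $h$-separated set.
By \eqref{eq:croke}, $|S|\le\sigma:=V/(c(h/2)^d)$. Put
$\theta=\frac12\sigma^{-1/N}$.

We sort $S$ into clusters, in $N$ rounds. A round begins with the set $R$ of
points not yet in a cluster. Choose $x\in R$, and let $j\ge0$ be least with
\[
|R\cap\bar B(x,5h(j+1))|\le(1+\theta)\,|R\cap\bar B(x,5hj)|.
\]
Make the smaller set a cluster, delete the larger set from $R$, and repeat
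until $R$ is empty. The clusters of one round are more than $5h$ apart. At
most a fraction $\theta$ of the points is left for the next round. Since
$\theta^N\sigma<1$, none is left after $N$ rounds.

Let $A_i$ be the closed $h$-neighborhood of the union of the clusters of round
$i$. These sets cover $M$. The $h$-neighborhood of $A_i$ is a disjoint union
of open sets, each contained in a ball of radius $5h(j+1)$. By minimality,
$(1+\theta)^j\le\sigma$, so $j\le4\sigma^{1/N}\log\sigma$. As $N\ge4d$, the
radius is at most
\[
C\,h\,\sigma^{2/N}\le C'h^{1/2}V^{2/N}=C'\kappa^{1/2},
\]
with $C$ and $C'$ depending only on $d$ and $N$. For small $\kappa$ this is
less than $1$, and the balls are contractible.
\end{proof}

\begin{lemma}\label{lem:nerve}
For $0<\epsilon\le1$ and every integer $J\ge1$, we have
$b_\epsilon(M)\le C(d,J)\,(V\epsilon^{-d})^{1+d/J}$.
\end{lemma}

\begin{proof}
Let $r_0$ be a small multiple of $\epsilon$, the factor depending only on $d$.
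Define $\Lambda$ by $\Lambda^J=V/(c(10^{-J}r_0)^d)$. By \eqref{eq:croke} and
the pigeonhole principle, each $x$ has a radius
$r_x\in\{10^{-j}r_0\mid1\le j\le J\}$ with
\[
\vol B(x,10r_x)\le\Lambda\vol B(x,r_x).
\]
Among the balls $B(x,r_x)$ choose a maximal disjoint family $B_i=B(x_i,r_i)$,
taking larger radii first. There are at most $\Lambda^J$ of them, and the
doubled balls $2B_i$ cover~$M$.

Fix $i$ and a radius $r\ge r_i$. Consider the balls $B_j$ of radius $r$ for
which $2B_j$ meets $2B_i$. If $B_{j_0}$ has the least volume among them, then
all of them lie in $10B_{j_0}$. So there are at most $\Lambda$ of them. Let
$K$ be the $d$-skeleton of the nerve of $\{2B_i\}$. Counting each simplex at a
vertex of least radius, we see that $K$ has at most
\begin{equation}\label{eq:count}
(d+1)\Lambda^J(J\Lambda)^d=C(d,J)\,(V\epsilon^{-d})^{1+d/J}
\end{equation}
simplices.

The cover $\{2B_i\}$ has a shrinking of multiplicity at most $d+1$. A
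subordinate partition of unity gives $f\colon M\to K$. Define $g\colon K\to M$
by sending the vertex $i$ to $x_i$, and extending over successive skeleta
inside contractible balls. The image of each simplex then has diameter at most
$C(d)r_0$, and $gf$ moves points by at most $C(d)r_0$. So $gf$ is homotopic to
the identity along short geodesics. If $r_0/\epsilon$ is small enough, every
inclusion $O\to O^\epsilon$ therefore factors up to homotopy through the
smallest subcomplex of $K$ containing $f(O)$. Its rank is at most the number
in~\eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Take $N$ and $h$ as in Lemma~\ref{lem:cover}, and apply Theorem~\ref{thm:size}
to the metric multiplied by $1/h$. We may assume $\epsilon_N\le1$. With
Lemma~\ref{lem:nerve} we obtain
\[
|\rhot(M,\phi)|\le C_N\,b_{\epsilon_Nh}(M)\le C(d,N,J)\,V^{(1+4d/N)(1+d/J)}.
\]
For large $N$ and $J$ the exponent is less than $1+\delta$. Since $V$ is
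bounded below, the inequality follows.

The connected sum of $r$ copies of $L(3,1)$ has a metric with injectivity
radius at least $1$ and volume proportional to $r$. By \eqref{eq:lens} it has
an invariant equal to $2r/9$. Its product with $\mathbb{CP}^{2k-2}$ rules out
$\delta<0$, by \eqref{eq:product}.

Now let $k\ge2$. Take a closed complex hyperbolic manifold of complex
dimension $2k-2$~\cite{Borel}. Its signature is nonzero, by Hirzebruch
proportionality. Its fundamental group is residually finite, so it has finite
covers $X_j$, of degrees $D_j$, whose injectivity radii $R_j$ tend to
infinity. Rescale $X_j$ and $L(3,1)$ to have injectivity radius $1$. The
volume of $L(3,1)\times X_j$ is then a fixed multiple of $D_jR_j^{-(4k-4)}$.
By \eqref{eq:product}, the invariant pulled back from $L(3,1)$ is a fixed
nonzero multiple of $D_j$. This rules out $\delta=0$.
\end{proof}

\end{document}
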